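\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{prop*}{Proposition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{constr}[thm]{Construction}
\newtheorem{convention}[thm]{Convention}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spgl}{\mathrm{Sp}_{\mathrm{gl}}}
\newcommand{\Glo}{\mathrm{Glo}}
\newcommand{\Epi}{\mathrm{Epi}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\Age}{\mathrm{Age}}
\newcommand{\op}{\mathrm{op}}
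\DeclareMathOperator*{\colim}{colim}
\newcommand{\sslash}{/\!\!/}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Jj}{\mathcal J}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Rr}{\mathcal R}

\title[Chromatic global homotopy theory via profinite groups]{Chromatic global homotopy theory\\ via profinite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how chromatic heights interact in compact $E(n)$-local global spectra. Acyclicity at height $h$ of the geometric fixed points for a finitely generated profinite group $T$ forces acyclicity at height $h-k$ for a group $T'$ if and only if $T'$ arises from $T$ by $k$ successive extensions with quotient $\Z_p$. For the family of finite nilpotent groups and all of its multiplicative subfamilies, we moreover compute the whole Balmer spectrum, including its topology, and classify all thick ideals.
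\end{abstract}

\maketitle

\section*{Introduction}
The \emph{thick subcategory theorem} of Hopkins and Smith \cite{HS} has two halves. The first says that Morava $K$-theories decide whether one finite $p$-local spectrum can be built from another. The second says which vanishing patterns occur: $K(h)$-acyclicity implies $K(h-1)$-acyclicity, and there are no other constraints.

For genuine $G$-spectra, with $G$ a finite group, the relevant invariants are the Morava $K$-theories of the geometric fixed points. Balmer and Sanders \cite{BS} showed that these account for all prime ideals of compact $G$-spectra. The second half, known as the \emph{blueshift problem}, turned out to be much harder. It was solved for abelian groups in \cite{BHNNNS}, for further $2$-groups by Kuhn and Lloyd \cite{KL}, and very recently for all finite groups by Burklund, Hausmann, Levy, and Meier \cite{BHLM}.

This paper treats the same two questions in \emph{global} homotopy theory \cite{Schwede,Hausmann}, where all finite groups act at once. Lenz \cite{Lenz} proved that global spectra are spectral Mackey functors on a category of spans of finite groupoids. The compact global spectra are thus the ones that are finitely built from the representable Mackey functors $\BB G$, the suspension spectra of the global classifying spaces. The equivariant theorems do not apply to them: for $G\ne1$ the object $\BB G$ is not dualizable, and its underlying spectrum $\Sigma^\infty_+BG$ is not finite. Even the classical constraint is lost, as the cofiber of the Kahn--Priddy map $\Sigma^\infty B\Sigma_p\to\mathbb S$ underlies a compact global spectrum and is $K(1)$-acyclic without being rationally trivial. Barrero, Barthel, Pol, Strickland, and Williamson \cite{BBPSW2} have computed the Balmer spectrum of \emph{rational} global spectra for elementary abelian groups and for several families of bounded rank, and they discovered that profinite groups contribute additional primes. We know of no computation in the literature at positive height.

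We show that profinite groups are also what connects the different heights. Fix a prime $p$ and an integer $n\ge0$, and let $\Kk_n$ be the category of compact $E(n)$-local global spectra. Geometric fixed points extend to profinite groups $T$ by passing to the colimit over finite quotients, and for $0\le h\le n$ we obtain a prime ideal
\[
\Pp(T,h)=\{X\in\Kk_n: K(h)_*\Phi^TX=0\}.
\]
We call $T$ \emph{small} if it has only finitely many continuous homomorphisms to each finite group; finite and topologically finitely generated groups are examples. Our first result solves the blueshift problem for these primes.

\begin{introthm}[Theorem~\ref{thm:blueshift}]\label{introthm:blueshift}
Let $T$ be a small profinite group. The prime ideals of $\Kk_n$ containing $\Pp(T,h)$ are precisely the ideals $\Pp(T',h-k)$ for which $0\le k\le h$ and there is a chain of closed subgroups
\[
T\cong T_0\trianglelefteq T_1\trianglelefteq\dots\trianglelefteq T_k=T'\qquad\text{with}\qquad T_i/T_{i-1}\cong\Z_p.
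\]
Each of these ideals determines $k$ and the isomorphism class of $T'$.
\end{introthm}

For example, let $p=2$ and suppose that the underlying spectrum of a compact global spectrum $X$ is $K(2)$-acyclic. Then $\Phi^TX$ is rationally trivial for $T=\Z_2^2$, as the character theory of Hopkins, Kuhn, and Ravenel \cite{HKR} suggests, but also for the pro-$2$ completion of the fundamental group of the Klein bottle. On the other hand, there are no inclusions at all between the primes attached to \emph{finite} groups. Hence any finite pattern of vanishing and non-vanishing of the groups $K(h)_*\Phi^GX$ with $h\le n$ is realized in $\Kk_n$.

For nilpotent groups we obtain both halves of the thick subcategory theorem. Let $\Ff$ be a class of finite groups closed under subgroups, quotients, and finite products, and let $\Kk_n(\Ff)$ be the corresponding category of compact $E(n)$-local $\Ff$-global spectra. The \emph{age} of a pro-$\Ff$ group is the set of isomorphism classes of its finite quotients. We give the set $\Age(\Ff)$ of all ages the topology induced by the product topology on the power set.

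\begin{introthm}[Theorems~\ref{thm:points} and~\ref{thm:topology}]\label{introthm:nilpotent}
Assume that $\Ff$ consists of nilpotent groups.
\begin{enumerate}
\item The prime $\Pp(T,h)$ only depends on $h$ and on the age $U$ of $T$. This identifies $\Spc(\Kk_n(\Ff))$, in its constructible topology, with $\Age(\Ff)\times\{0,\dots,n\}$.
\item The inclusions between primes are given by an explicit group theoretic rule. For the family of all finite $p$-groups, this is the rule of Theorem~\ref{introthm:blueshift} if $T$ is finitely generated. Otherwise, $\Pp(U,h)\subset\Pp(U',h-k)$ if and only if $k\ge0$ and every group in $U'$ arises from a group in $U$ by $k$ successive extensions with cyclic quotient.
\item Every thick ideal is radical, so thick ideals correspond to Thomason subsets. An object $X$ lies in the thick ideal generated by $Y$ if and only if $K(h)_*\Phi^GY=0$ implies $K(h)_*\Phi^GX=0$ for all $G\in\Ff$ and $h\le n$.
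\end{enumerate}
\end{introthm}

This applies in particular to the families of all finite nilpotent groups and of all finite abelian groups.

The main idea is as follows. The $K(h)$-localization of $\Phi^GX$ is a local system on the $2$-type $B\mathrm{Aut}(BG)$. We show that what its cohomology sees at height $h-d$ is exactly the geometric fixed points of $X$ for the extensions $1\to G\to T'\to\Z_p^d\to1$. This produces the inclusions. Conversely, if all of these vanish, the local system is \emph{compact}. It can then be coned off without changing $X$ at any lower height, and this rules out all other inclusions.

The implications in Theorem~\ref{introthm:blueshift} hold for all compact global spectra, without any localization. Their sharpness is proved only $E(n)$-locally, and we make no claim about infinite height; see Remark~\ref{rk:integral}.

\subsection*{Historical remark}
The rational primes $\Pp(T,0)$ were introduced in \cite{BBPSW2}, and Lemma~\ref{lemma:small} adapts the analysis of families of bounded rank given there. Our description of the monochromatic layers is a global form of Glasman's splitting of $K(h)$-local Mackey functors \cite{Glasman}; at height $0$ it is due to Schwede and Wimmer, see \cite[Theorem~D]{BBPSW2}. The idea of studying a compact object through its largest cell is used rationally in \cite{BBPSW1}, and that of detecting inclusions of primes by Tate constructions goes back to \cite{BS}. Our main external input is the character theory of Hopkins--Kuhn--Ravenel \cite{HKR}, Stapleton \cite{Stapleton}, and Lurie \cite{Lurie}.

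\subsection*{Outline}
In Section~\ref{sec:geometric} we describe the monochromatic layers of $\Kk_n(\Ff)$ and attach a height and an age to every prime. Section~\ref{sec:blueshift} contains the character formula, the compactness criterion, and the proof of Theorem~\ref{introthm:blueshift}. In Section~\ref{sec:nilpotent} we prove Theorem~\ref{introthm:nilpotent}, using a splitting result that is established in the appendix.

\section{Geometric fixed points}\label{sec:geometric}
In this section we set up the categories we work with and show that, at a fixed height, they are categories of presheaves on finite groups and surjections.

\subsection{A reminder on global spectra}
We write $\Glo$ for the $(2,1)$-category of the groupoids $BG$ with $G$ finite, so that $\Glo(G,H)=\Hom(G,H)\sslash H$. The surjections form a wide subcategory $\Epi$, and $\Epi_U$ denotes its full subcategory on a class $U$ of groups. A global space is a presheaf on $\Glo$. It has an underlying $G$-space for every $G$, and we write $Z\mapsto Z\sslash G$ for the left adjoint of this construction.

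Let $\Spgl$ be the $\infty$-category of global spectra for the family of finite groups, or equivalently \cite{Lenz} of global spectral Mackey functors. Mapping spectra are denoted by $\map$, and functor categories carry the pointwise tensor product.

\begin{thm}\label{thm:reminder}
There are symmetric monoidal left adjoints $\Sigma^\infty_+$ from global spaces to $\Spgl$, $(-)_G\colon\Spgl\to\Sp_G$, and $\Phi\colon\Spgl\to\Fun(\Epi^\op,\Sp)$ with the following properties.
\begin{enumerate}
\item For a $G$-space $Z$, the unit $Z\to(Z\sslash G)_G$ induces an equivalence
\[
\map(\Sigma^\infty_+(Z\sslash G),X)\simeq\map_G(\Sigma^\infty_+Z,X_G).
\]
In particular, $\BB G\coloneqq\Sigma^\infty_+BG$ corepresents the genuine fixed points $X^G$, and these objects are compact generators.
\item We have $(\Phi X)(G)=\Phi^G(X_G)$. The composite $\Phi\Sigma^\infty_+$ is restriction to $\Epi$ followed by $\Sigma^\infty_+$, compatibly with the usual equivalences $\Phi^G\Sigma^\infty_+\simeq\Sigma^\infty_+(-)^G$.
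\end{enumerate}
\begin{proof}
By \cite{LNP}, global spaces and global spectra are symmetric monoidally equivalent to the partially lax limits over $\Glo^\op$ of the categories of $G$-spaces and of $G$-spectra. In these terms the adjunction $\Sigma^\infty_+\dashv\Omega^\infty$ is formed one group at a time, which gives (1). The functor $\Phi$ is obtained by restricting to $\Epi^\op$ and applying the functors $\Phi^G$, which are natural with respect to inflation; see \cite{BDL} and \cite{BBPSW2}.
\end{proof}
\end{thm}

Put $e_G=\Sigma^\infty_+\Epi(-,G)$. Sorting homomorphisms by their images gives
\begin{equation}\label{eq:splitting}
\Phi\BB G\simeq\bigoplus_{(H)\le G}(e_H)_{h(N_GH/H)}.
\end{equation}
The summand for $H=G$ is $e_G$. If $E\mathfrak P$ is the universal space for the proper subgroups of $G$, then the other summands make up $\Phi\Sigma^\infty_+(E\mathfrak P\sslash G)$. Note that $E\mathfrak P\sslash G$ is the colimit of the objects $BH$ over the category of orbits $G/H$ with $H\ne G$.

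\begin{convention}
Throughout, $p$ is a fixed prime and $\Ff$ is a class of finite groups closed under isomorphisms, subgroups, quotients, and finite products. We identify subclasses of $\Ff$ with sets of isomorphism classes. Homomorphisms of profinite groups are continuous. An \emph{ideal} is a thick tensor ideal, and $\langle-\rangle$ denotes the ideal generated by a collection of objects.
\end{convention}

\begin{defi}
For $X\in\Spgl$ put $L_nX=L_n\mathbb S\otimes X$. We write $\Kk_n=\Kk_n(\Ff)$ for the thick subcategory generated by the $L_n\BB G$ with $G\in\Ff$. An object has \emph{level $m$} if it lies in the thick subcategory generated by those $L_n\BB G$ for which in addition $|G|\le m$.
\end{defi}

Every object of $\Kk_n$ has some level. As $\BB G\otimes\BB H\simeq\BB(G\times H)$, the category $\Kk_n$ is closed under tensor products.

\begin{constr}
For a presheaf $Y$ on $\Epi$ and a profinite group $T$ we put $Y(T)=\colim_JY(T/J)$, where $J$ runs through the open normal subgroups. As this colimit is filtered, $\Phi^TX\coloneqq(\Phi X)(T)$ is symmetric monoidal in $X$, and $\Phi^T\BB H=\Sigma^\infty_+\Hom(T,H)\sslash H$.

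We write $T_\Ff$ for the maximal pro-$\Ff$ quotient of $T$, and $T_{[m]}$ for the quotient of $T$ by the intersection of the kernels of all homomorphisms to groups in $\Ff$ of order at most $m$. Checking on generators, we see that
\begin{equation}\label{eq:level}
\Phi^{T_{[m]}}X\simeq\Phi^{T_\Ff}X\simeq\Phi^TX\qquad\text{for $X\in\Kk_n$ of level $m$.}
\end{equation}
If $T$ is small, then $T_{[m]}$ is finite. In this case $T$ has exactly one open normal subgroup with quotient isomorphic to $T_{[m]}$, because any such subgroup contains the above intersection and has the same index.
\end{constr}

\subsection{A reminder on chromatic homotopy theory}
We set $K(0)=H\mathbb Q$ and choose finite $p$-local spectra $V_h$ of type $h$, with $V_0=\mathbb S_{(p)}$. We will use the following results.
\begin{enumerate}
\item[(C1)] The localization $L_n$ is smashing. For $h\le n$ the kernel of $L_h$ on $L_n\Sp$ is the localizing subcategory generated by $L_nV_{h+1}$ \cite[Section~6]{HoveyStrickland}.
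\item[(C2)] The tensor product of an $E(h)$-local spectrum with a finite spectrum of type $h$ is $K(h)$-local. The object $L_hV_h$ is compact in $\Sp_{K(h)}$, and every non-zero compact object generates $\Sp_{K(h)}$ \cite[Section~7]{HoveyStrickland}.
\item[(C3)] If $f$ is a map of spaces with $\pi$-finite fibers, then $f_!\simeq f_*$ on local systems of $K(h)$-local spectra. In particular, limits over $\pi$-finite spaces preserve colimits in $\Sp_{K(h)}$ \cite{HopkinsLurie}.
\item[(C4)] For $h\ge1$ the spectrum $L_h\mathbb S$ lies in the thick subcategory generated by the spectra $E_h\otimes Z$ with $Z\in\Sp$, where $E_h$ is Morava $E$-theory. This is the Hopkins--Ravenel theorem \cite[Chapter~8]{Ravenel}.
\end{enumerate}
We will also freely use Neeman's localization theorem \cite{Neeman}. It says that a compact object in the localizing subcategory generated by a set of compact objects lies in the thick subcategory they generate, and that the compact objects of the resulting quotient form the idempotent completion of the Verdier quotient of compact objects.

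\subsection{The monochromatic layers as presheaves}
The following lemma is a form of the splitting in \cite[Section~4]{Glasman}. We include a proof.

\begin{lemma}\label{lemma:equivariant}
Let $Y$ be a $G$-spectrum such that $Y^H$ is $K(h)$-local for all $H\le G$. Then the natural map $\map_G(\widetilde E\mathfrak P,Y)\to L_{K(h)}\Phi^GY$ is an equivalence.
\begin{proof}
For $H\le G$ with Weyl group $\Gamma$, let $R_H$ be the right adjoint of the functor $\Phi^H\colon\Sp_G\to\Fun(B\Gamma,\Sp)$. Then $(R_HM)^{H'}=\map((G/H')^H_+,M)^{h\Gamma}$. This is $K(h)$-local if $M$ is, it vanishes unless $H$ is subconjugate to $H'$, and it is $M$ for $H'=H$.

If $H$ is minimal with $Y^H\ne0$, then $Y^H\simeq\Phi^HY$, and the fiber of $Y\to R_H\Phi^HY$ has trivial fixed points on a strictly larger family of subgroups than $Y$. By induction we may therefore assume that $Y=R_HM$ for a $K(h)$-local $M$.

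For $H=G$, both maps $\map_G(\widetilde E\mathfrak P,Y)\to Y^G\to\Phi^GY$ are equivalences. For $H\ne G$ the source vanishes by adjunction. If $\rho$ is the reduced regular representation, then $\Phi^GY=\colim_k(S^{k\rho^H}\otimes M)^{h\Gamma}$. As $\rho^H\ne0$, this is $K(h)$-acyclic by (C3).
\end{proof}
\end{lemma}

\begin{prop}\label{prop:local}
Let $\Ee\in\Spgl$ be such that all $\Ee^G$ are $K(h)$-local. Then $\map(X,\Ee)\to\map(\Phi X,L_{K(h)}\Phi\Ee)$ is an equivalence for every $X\in\Spgl$.
\begin{proof}
The objects $X$ for which this holds form a localizing subcategory. We show by induction on $|G|$ that it contains $\BB G$. It contains $\Sigma^\infty_+(E\mathfrak P\sslash G)$ by the induction hypothesis. The cofiber of $\Sigma^\infty_+(E\mathfrak P\sslash G)\to\BB G$ is sent to $e_G$ by $\Phi$, and for this cofiber Theorem~\ref{thm:reminder} identifies our map with the one from Lemma~\ref{lemma:equivariant}.
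\end{proof}
\end{prop}

When the height $h$ is understood we abbreviate $V=L_hV_h$. We let $\Mm_h\subset\Kk_h$ be the ideal generated by $V$, and we write
\[
\widehat\Phi=L_{K(h)}\Phi\colon\Kk_h\to\Dd_h\coloneqq\Fun(\Epi_\Ff^\op,\Sp_{K(h)}).
\]
The objects $V\otimes e_G$ with $G\in\Ff$ are compact generators of $\Dd_h$. By (C3) their values are compact, hence so are the values of any compact object.

\begin{cor}\label{cor:layer}
For $Y\in\Mm_h$ and $X\in\Kk_h$ we have $\map(Y,X)\simeq\map(\widehat\Phi Y,\widehat\Phi X)$. The functor $\widehat\Phi$ restricts to an equivalence between $\Mm_h$ and the compact objects of $\Dd_h$. Under this equivalence, the ideals of $\Kk_h$ contained in $\Mm_h$ are the thick subcategories closed under tensoring with all $e_G$, $G\in\Ff$.
\begin{proof}
For the first claim we may take $Y=V_h\otimes L_h\BB G$ and apply Proposition~\ref{prop:local} to $DV_h\otimes X$; by \eqref{eq:splitting}, maps out of $\Phi\BB G$ can be computed on $\Epi_\Ff$.

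By \eqref{eq:splitting} and (C3) the object $V\otimes\Phi\BB G$ is compact, and it has $V\otimes e_G$ as a summand. As $\Mm_h$ is idempotent complete, the second claim follows. Finally, $Y\otimes e_G$ is a summand of $Y\otimes\Phi\BB G$, which in turn lies in the localizing subcategory generated by the $Y\otimes e_H$ with $H\le G$.
\end{proof}
\end{cor}

From now on we identify $\Mm_h$ with the compact objects of $\Dd_h$.

\begin{constr}\label{constr:cells}
For $G\in\Ff$ let $i\colon W_G\hookrightarrow\Epi_\Ff$ be the full subcategory on $G$. This is the connected $\pi$-finite space $B\mathrm{Aut}(BG)$. Left Kan extension along $i$ is given by
\begin{equation}\label{eq:induced}
(i_!N)(T)=\bigoplus_{J\trianglelefteq T,\ T/J\cong G}N(T/J).
\end{equation}
It sends compact local systems of $K(h)$-local spectra into the thick subcategory generated by $V\otimes e_G$.
\end{constr}

\begin{lemma}\label{lemma:restriction}
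Let $U\subset\Ff$ be closed under quotients, and let $\Nn_U\subset\Mm_h$ be the ideal of objects vanishing on $U$. Then $\Nn_U$ is the thick subcategory generated by the $V\otimes e_H$ with $H\notin U$, and restriction embeds $\Mm_h/\Nn_U$ fully faithfully into $\Fun(\Epi_U^\op,\Sp_{K(h)})$.
\begin{proof}
Restriction from $\Dd_h$ has a fully faithful right adjoint. Its kernel contains the compact objects $V\otimes e_H$ for $H\notin U$, and these generate it, since they detect the values outside of $U$. Now apply Neeman's theorem.
\end{proof}
\end{lemma}

\subsection{The height and the age of a prime}
By the K\"unneth theorem, $\Pp(T,h)=\{X\in\Kk_n:K(h)_*\Phi^TX=0\}$ is a prime ideal for every profinite group $T$ and every $h\le n$. It only depends on $T_\Ff$.

The \emph{height} of an arbitrary prime $\Qq\subset\Kk_n$ is the largest $h$ with $L_nV_h\notin\Qq$. By (C1) and Neeman's theorem, $\Kk_h$ is the idempotent completion of $\Kk_n/\langle L_nV_{h+1}\rangle$. Thus the ideals of $\Kk_h$ correspond to the ideals of $\Kk_n$ containing $L_nV_{h+1}$, and $\Spc(\Kk_h)$ is the quasi-compact open subspace of $\Spc(\Kk_n)$ consisting of the primes of height at most $h$ \cite[Section~3]{Balmer}. When comparing such ideals we may therefore assume that $n=h$. A prime $\Qq\subset\Kk_h$ of height $h$ is determined by $\Qq\cap\Mm_h$, since $X\in\Qq$ if and only if $V\otimes X\in\Qq$.

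\begin{defi}
An \emph{age} is a non-empty subset $U\subset\Ff$ that is closed under quotients and in which any two groups are quotients of a third. The \emph{age of a prime} $\Qq$ of height $h$, viewed as a prime of $\Kk_h$, is the set $\{G\in\Ff:V\otimes e_G\notin\Qq\}$.
\end{defi}

Every age has a cofinal tower of surjections, so the ages are precisely the sets of finite quotients of pro-$\Ff$ groups. The prime $\Pp(T,h)$ has height $h$, and its age is that of $T_\Ff$.

\begin{lemma}\label{lemma:age}
The age $U$ of a prime $\Qq\subset\Kk_h$ of height $h$ is an age, and $\Nn_U\subset\Qq$.
\begin{proof}
Clearly $1\in U$. If $H$ is a quotient of $G$, then $e_G$ is a retract of $e_G\otimes e_H$. Hence $U$ is closed under quotients, and $\Nn_U\subset\Qq$ by Lemma~\ref{lemma:restriction}. For $G,H\in U$ the object $(V\otimes e_G)\otimes(V\otimes e_H)$ is not in $\Qq$, so it is non-zero at some group in $U$. This group surjects onto both $G$ and $H$.
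\end{proof}
\end{lemma}

\begin{lemma}\label{lemma:small}
Let $T$ be a small pro-$\Ff$ group with age $U$, and let $\Qq$ be a prime of height $h$. If $\Qq$ has age $U$, or if $\Qq\supset\Pp(T,h)$, then $\Qq=\Pp(T,h)$.
\begin{proof}
We may assume that $n=h$. Suppose first that $\Qq$ has age $U$. Let $Y\in\Mm_h$ have level $m$ and put $B=T_{[m]}$. By \eqref{eq:level}, the natural map $Y(B)\otimes e_B\to Y\otimes e_B$ is an equivalence on $U$. If $Y(B)=0$, then $Y\otimes(V\otimes e_B)\in\Nn_U\subset\Qq$, and so $Y\in\Qq$. If $Y(B)\ne0$, then $V\otimes e_B\in\langle Y,\Nn_U\rangle$ by (C2), and so $Y\notin\Qq$. Thus $\Qq=\Pp(T,h)$.

Now suppose that $\Qq\supset\Pp(T,h)$, so that the age of $\Qq$ is contained in $U$. Let $B=T_{[m]}$ for any $m$. The constant local system $i^*V$ on $W_B$ is compact by (C3), and $i_!i^*V\to V$ is an equivalence at $T$ by \eqref{eq:induced}. Hence $V\in\langle V\otimes e_B,\Pp(T,h)\rangle$, which forces $V\otimes e_B\notin\Qq$. So $\Qq$ has age $U$.
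\end{proof}
\end{lemma}

\section{Blueshift}\label{sec:blueshift}
We now compare different heights. In the first two subsections we fix $1\le h\le n$ and a group $G\in\Ff$, and we write $E=E_h$ and $W=W_G$.

\subsection{Characters of global spectra}
For a $\pi$-finite space $A$ we put $L^dA=\colim_k\mathrm{Map}(B(\Z/p^k)^d,A)$.

\begin{thm}\label{thm:characters}
For $0\le t<h$ there is a non-zero $K(t)$-local commutative $E$-algebra $C_t$ with the following properties.
\begin{enumerate}
\item There is an equivalence of commutative algebras $C_t\otimes_EE^A\simeq C_t^{L^{h-t}A}$, natural in the $\pi$-finite space $A$.
\item An $E$-module $M$ with $C_t\otimes_EM=0$ is $K(t)$-acyclic.
\end{enumerate}
\begin{proof}
For finite groupoids $A$ this goes back to \cite{HKR} and \cite{Stapleton}. In general, $C_t$ is the $K(t)$-localization of the faithfully flat $L_{K(t)}E$-algebra that splits the $p$-divisible group of $E$ into its connected part and $(\mathbb Q_p/\Z_p)^{h-t}$ \cite[\S2.7]{Lurie}, whence (2). Statement (1) combines the comparison, character, and base change theorems for tempered cohomology \cite[\S\S4.2, 4.3, and 4.7]{Lurie}.
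\end{proof}
\end{thm}

\begin{constr}
By a \emph{$d$-extension} of a profinite group $T$ we mean an extension $1\to T\to T'\to\Z_p^d\to1$ of profinite groups.

A map $B(\Z/p^k)^d\to W$ classifies a fibration with fiber $BG$ and hence an extension of finite groups. Pulling back to larger and larger $k$, we obtain a functor $x\mapsto T_x$ from $L^dW$ to pro-objects in $\Epi$, where $T_x$ is a $d$-extension of $G$. Every $d$-extension of $G$ arises in this way, since it has an open normal subgroup that maps isomorphically onto $p^k\Z_p^d$ for some $k$.
\end{constr}

Theorem~\ref{thm:characters} says nothing about transfers. It nevertheless extends to compact global spectra, because the geometric fixed points of a $K(t)$-local global ring can be read off from its restriction maps.

\begin{prop}\label{prop:character}
Let $0\le t<h$ and $d=h-t$. For every $X\in\Kk_n$ there is an equivalence
\[
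C_t\otimes_E\map_W(\Phi X|_W,E)\simeq\lim_{x\in L^dW}\map(\Phi^{T_x}X,C_t).
\]
\begin{proof}
Applying the right adjoint of the symmetric monoidal functor $X\mapsto\Phi X|_W$ to the constant local system $E$ gives a commutative $E$-algebra $\Rr$ in $\Spgl$. Put $\Ee=C_t\otimes_E\Rr$. Both are $E(n)$-local, so by compactness of $X$ the left hand side is $\map(X,\Ee)$.

For a finite group $H$ let $A(H)=\colim_{w\in W}\Glo(w,H)$. This $\pi$-finite space classifies fibrations with fiber $BG$ together with a map from the total space to $BH$. The fiber of $L^dA(H)\to L^dW$ over $x$ is therefore $\Hom(T_x,H)\sslash H$. Let $S(H)\subset L^dA(H)$ be the union of the components belonging to surjections. Theorem~\ref{thm:characters} gives equivalences of commutative rings
\[
\Ee^H\simeq C_t\otimes_EE^{A(H)}\simeq C_t^{L^dA(H)},
\]
natural in $H\in\Glo$. In particular, Proposition~\ref{prop:local} applies to $\Ee$ at height $t$. Together with \eqref{eq:splitting} it shows that the ring map
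\[
\Ee^H\to L_{K(t)}\Phi^H\Ee\times\lim_{H/H',\ H'\ne H}\Ee^{H'}
\]
is an equivalence.

Looking at the fibers over $L^dW$, we see that the colimit of the spaces $L^dA(H')$ over these orbits is the complement of $S(H)$ in $L^dA(H)$. So the second component of the above map is restriction to this complement. The first component $\Ee^H\to L_{K(t)}\Phi^H\Ee$ is therefore the localization at the characteristic function of $S(H)$, and the same is true of $\Ee^H\to C_t^{S(H)}$. Both maps are natural in $H\in\Epi$, and both targets map by equivalences to their pushout in commutative rings. Thus $L_{K(t)}\Phi\Ee\simeq C_t^{S(-)}$ as presheaves on $\Epi$, and Proposition~\ref{prop:local} yields
\[
\map(X,\Ee)\simeq\lim_{x\in L^dW}\map\big(\Phi X,C_t^{\Epi(T_x,-)}\big)\simeq\lim_{x\in L^dW}\map(\Phi^{T_x}X,C_t).\qedhere
\]
\end{proof}
\end{prop}

The cohomology of a non-zero local system can vanish. The next lemma lets us pass from cohomology to endomorphism rings, where this does not happen.

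\begin{lemma}\label{lemma:duality}
Let $Z$ be a space and let $\Psi\colon\Spgl\to\Fun(Z,\Sp)$ be a symmetric monoidal left adjoint such that each $\Psi\BB H$ is the fiberwise suspension spectrum of a family of finite groupoids. Let $C$ be a $K(t)$-local spectrum, $t\le n$. Then for $X\in\Kk_n$ the spectrum $\map_Z(\Psi X,L_{K(t)}(C\otimes\Psi X))$ lies in the thick subcategory generated by the spectra $\map_Z(\Psi(X\otimes\BB H),C)$ with $H\in\Ff$.
\begin{proof}
The functor $X'\mapsto\map_Z(\Psi X,L_{K(t)}(C\otimes\Psi X'))$ is exact. By (C3) the local system $L_{K(t)}(C\otimes\Psi\BB H)$ is equivalent to the function object $\map(\Psi\BB H,C)$, so this functor sends $L_n\BB H$ to $\map_Z(\Psi(X\otimes\BB H),C)$.
\end{proof}
\end{lemma}

\begin{cor}\label{cor:inclusion}
If $T'$ is a $d$-extension of a small pro-$\Ff$ group $T$ and $1\le d\le h$, then $\Pp(T,h)\subset\Pp(T',h-d)$.
\begin{proof}
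Let $X\in\Pp(T,h)$ have level $m$ and put $t=h-d$. The kernel of $T\to T_{[m]}$ is normal in $T'$ and maps trivially to $T'_{[m]}$. By \eqref{eq:level} we may divide it out and assume that $T=G$ is finite.

The left hand side of Proposition~\ref{prop:character} then vanishes for all the objects $X\otimes\BB H$. We apply Lemma~\ref{lemma:duality} to $\Psi=(\Phi^{T_x})_{x\in L^dW}$. It shows that $L_{K(t)}(C_t\otimes\Psi X)$ has trivial endomorphism ring as a local system of $C_t$-modules, so it is zero. As $K(t)_*C_t\ne0$, all $\Phi^{T_x}X$ are $K(t)$-acyclic.
\end{proof}
\end{cor}

\subsection{Attaching monochromatic cells}
The following proposition is the source of all the objects we use to separate primes of different heights.

\begin{prop}\label{prop:cone}
Let $X\in\Kk_h$ lie in $\Pp(T',h-d)$ for all $1\le d\le h$ and all $d$-extensions $T'$ of $G$. Then the local system $N=\widehat\Phi X|_W$ of $K(h)$-local spectra is compact. Consequently $i_!N\in\Mm_h$, and there is a map $i_!N\to X$ in $\Kk_h$ that becomes an equivalence at $G$ after applying $\widehat\Phi$.
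\begin{proof}
The hypothesis also holds for each $X\otimes\BB H$. By Proposition~\ref{prop:character} and Theorem~\ref{thm:characters}(2), the spectra $\map_W(\Phi(X\otimes\BB H)|_W,E)$ are thus $K(t)$-acyclic for all $t<h$, i.e.\ they are $E(h-1)$-acyclic. By Lemma~\ref{lemma:duality} the same holds for
\[
R_E=\map_W\big(N,L_{K(h)}(E\otimes N)\big),
\]
which is the ring of $E$-linear endomorphisms of $L_{K(h)}(E\otimes N)$. For every spectrum $Z$ the spectrum $\map_W(N,L_{K(h)}(E\otimes Z\otimes N))$ is an $R_E$-module, so it is $E(h-1)$-acyclic as well. We conclude from (C4) that $R=\map_W(N,N)$ is $E(h-1)$-acyclic.

By (C1), the fiber of $L_h\mathbb S\to L_{h-1}\mathbb S$ is a filtered colimit of objects $F_\alpha$ in the thick subcategory generated by $V$. As $R$ is $E(h)$-local and $L_{h-1}R=0$, we have $R\simeq\colim_\alpha F_\alpha\otimes R$. The unit of $R$ thus lifts to some $F_\alpha\otimes R\simeq\map_W(N,F_\alpha\otimes N)$, which makes $N$ a retract of $F_\alpha\otimes N$. The latter lies in the thick subcategory generated by the local systems $V\otimes\Phi\BB H|_W$. These corepresent the functors $\lim_{A(H)}\map(V,-)$, where $A(H)\to W$ is as in the proof of Proposition~\ref{prop:character}, so they are compact by (C3). Hence $N$ is compact.

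Finally, the counit $i_!N\to\widehat\Phi X$ comes from a map in $\Kk_h$ by Corollary~\ref{cor:layer}.
\end{proof}
\end{prop}

\subsection{Inclusions of primes}
\begin{defi}
We say that a pro-$\Ff$ group arises from a pro-$\Ff$ group $T$ \emph{in one step} if it is isomorphic to $T'_\Ff$ for a $1$-extension $T'$ of $T$.
\end{defi}

Steps preserve smallness. If $T'$ is a $d$-extension of $T$, then $T'_\Ff$ arises from $T$ in $d$ steps. Indeed, let $T_j\le T'$ be the preimage of $\Z_p^j$. The kernel of $T_j\to(T_j)_\Ff$ is normal in $T_{j+1}$, and it maps trivially to $(T_{j+1})_\Ff$ because $\Ff$ is closed under subgroups. So $(T_{j+1})_\Ff$ arises from $(T_j)_\Ff$ in one step.

For the family of all finite groups, the following is Theorem~\ref{introthm:blueshift}.

\begin{thm}\label{thm:blueshift}
Let $T$ be a small pro-$\Ff$ group and let $0\le h\le n$. The primes of $\Kk_n(\Ff)$ containing $\Pp(T,h)$ are precisely the $\Pp(T',h-k)$, where $0\le k\le h$ and $T'$ arises from $T$ in $k$ steps. Each of them determines $k$ and the isomorphism class of $T'$.
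\begin{proof}
A prime determines its height and its age. The age of a small group $T'$ determines each $T'_{[m]}$, as its largest member $H$ with $H=H_{[m]}$. It thus determines $T'$, since an inverse limit of non-empty finite sets of isomorphisms is non-empty. The listed primes contain $\Pp(T,h)$ by Corollary~\ref{cor:inclusion}.

For the converse we use induction on $h$, and we may assume that $n=h$. Let $\Qq\supset\Pp(T,h)$ be a prime. If it has height $h$, then $\Qq=\Pp(T,h)$ by Lemma~\ref{lemma:small}. Otherwise $\Mm_h\subset\Qq$. By the induction hypothesis it then suffices to show that $\Qq\supset\Pp(T',h-d)$ for some $1\le d\le h$ and some $d$-extension $T'$ of $T$. Assume that this fails.

For a finite group $G$ let $\Ext_d(G)$ be the set of equivalence classes of $d$-extensions of $G$. It is finite, because there are finitely many outer actions of $\Z_p^d$ on $G$, and the cohomology of $\Z_p^d$ with finite coefficients is finite. Every point of the profinite set $\Xi_d=\lim_m\Ext_d(T_{[m]})$ comes from a $d$-extension $T'$ of $T$, namely the limit of a tower of representatives. By \eqref{eq:level}, whether an object of level $m$ lies in $\Pp(T',h-d)$ only depends on the image of this point in $\Ext_d(T_{[m]})$.

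By assumption, each $\Pp(T',h-d)$ contains an object outside of $\Qq$, and by compactness of the $\Xi_d$ finitely many objects suffice. Their tensor product $X$ is not in $\Qq$, but it lies in $\Pp(T',h-d)$ for all $d$ and $T'$. Let $X$ have level $m_0$. Choose $m\ge m_0$ such that $\Ext_d(T_{[m]})$ and $\Xi_d$ have the same image in $\Ext_d(T_{[m_0]})$ for all $1\le d\le h$. Then $X$ satisfies the hypothesis of Proposition~\ref{prop:cone} for $G=T_{[m]}$.

By \eqref{eq:level} and \eqref{eq:induced}, the resulting map $i_!N\to X$ is a $K(h)$-equivalence on $\Phi^T$. Its cofiber therefore lies in $\Pp(T,h)\subset\Qq$. As also $i_!N\in\Mm_h\subset\Qq$, we get $X\in\Qq$, a contradiction.
\end{proof}
\end{thm}

\begin{cor}
Let $\Ff$ be the family of all finite groups, and let $I,J$ be disjoint finite sets of pairs $(G,h)$ with $G\in\Ff$ and $h\le n$. Then there is an $X\in\Kk_n$ such that $K(h)_*\Phi^GX$ vanishes for all pairs in $I$ and for no pair in $J$.
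\begin{proof}
A positive number of steps always produces an infinite group, so the primes $\Pp(G,h)$ are pairwise incomparable. Choose $X_{a,b}\in\Pp(a)\smallsetminus\Pp(b)$ for $a\in I$ and $b\in J$, and take $X=\bigoplus_b\bigotimes_aX_{a,b}$.
\end{proof}
\end{cor}

We will also need a bound that applies to groups which are not small.

\begin{defi}
For $U\subset\Ff$ closed under quotients, $U^+$ denotes the set of all $H\in\Ff$ that have a normal subgroup $H'\in U$ such that $H/H'$ is a cyclic $p$-group. This is again closed under quotients, and we write $U^{+k}$ for the $k$-fold iterate.
\end{defi}

\begin{prop}\label{prop:bound}
Let $U\subset\Ff$ be closed under quotients, and let $\Qq$ be a prime of height $t$ containing $\Ii(U,h)\coloneqq\bigcap_{G\in U}\Pp(G,h)$. Then $t\le h$, and the age of $\Qq$ is contained in $U^{+(h-t)}$.
\begin{proof}
As $L_nV_{h+1}\in\Ii(U,h)$, we have $t\le h$ and may assume that $n=h$. If $t=h$, the claim follows from $\Nn_U\subset\Ii(U,h)$. If $t<h$, it suffices by induction on $h$ to show that $\Qq\supset\Ii(U^{+d},h-d)$ for some $1\le d\le h$.

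Otherwise, a tensor product of $h$ objects yields an $X\notin\Qq$ that lies in all of these ideals. If $T'$ is a $d$-extension of a group $G\in U$, then all finite quotients of $T'_\Ff$ lie in $U^{+d}$. So $X$ satisfies the hypothesis of Proposition~\ref{prop:cone} for every $G\in U$.

Let $X$ have level $m$, and list the groups in $U$ of order at most $m$ as $G_1,\dots,G_r$, by increasing order. For $j=1,\dots,r$ in turn, replace $X$ by the cofiber of the map that Proposition~\ref{prop:cone} provides for $G_j$. This does not affect the Morava $K$-theories of geometric fixed points below height $h$, and by \eqref{eq:induced} it does not change the values at $G_1,\dots,G_{j-1}$. The new object still has level $m$, and it is still not in $\Qq$, since $\Mm_h\subset\Qq$.

In the end $\widehat\Phi X$ vanishes at all $G_j$. As $X$ has level $m$, the restriction of $\widehat\Phi X$ to $\Epi_U$ lies in the localizing subcategory generated by the $e_{G_j}$, so it is zero. Thus $X\in\Ii(U,h)\subset\Qq$, a contradiction.
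\end{proof}
\end{prop}

\begin{rk}\label{rk:integral}
Applied to $L_nX$, Corollary~\ref{cor:inclusion} gives the same implications for any compact $X\in\Spgl$. On the other hand, Proposition~\ref{prop:cone} relies on descent to Morava $E$-theory, and the objects it constructs are $E(h)$-local. We do not know whether the list of inclusions remains complete for the unlocalized category at heights $h\ge2$.
\end{rk}

\section{The Balmer spectrum for nilpotent groups}\label{sec:nilpotent}
In this section $\Ff$ consists of nilpotent groups. We will first show that all primes come from profinite groups, and then assemble the topology from the results of Section~\ref{sec:blueshift}.

For a set $I$ of primes we write $G_I$ for the product of the Sylow $q$-subgroups of a (pro)nilpotent group $G$ with $q\in I$, and $U_I=\{G_I:G\in U\}$. A group $G$ lies in an age $U$ if and only if $G_q\in U_q$ for all primes $q$.

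\begin{defi}
We call a prime $q$ \emph{infinite} for an age $U$ if there is no bound on the minimal number of generators of the groups in $U_q$, and \emph{finite} otherwise.
\end{defi}

If $q$ is finite, then $U_q$ is the age of a finitely generated pro-$q$ group. If $q$ is infinite, then $U$ is closed under $A\mapsto A\times C_q$. Indeed, some $A'\in U_q$ surjects onto $A_q$ and needs more generators than $A_q$. It thus has a character $A'\to C_q$ that does not factor through $A_q$, and so it surjects onto $A_q\times C_q$.

\subsection{The points}
The key fact about infinite primes is the following.

\begin{prop}\label{prop:top-cell}
Let $U$ be a set of finite nilpotent groups that is closed under quotients, and such that $A\times C_q\in U$ whenever $A\in U$ and $q$ divides $|A|$. Let $Y\ne0$ be a compact object of $\Fun(\Epi_U^\op,\Sp_{K(h)})$. Then there are a group $A\in U$ and a compact $N\ne0$ in $\Sp_{K(h)}$ such that the constant presheaf $N$ is a retract of the restriction of $Y$ to the slice $(\Epi_U)_{/A}$.
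\end{prop}

The proof is given in the appendix.

\begin{prop}\label{prop:dichotomy}
Let $T$ be a pro-$\Ff$ group with age $U$ and let $Y\in\Mm_h$.
\begin{enumerate}
\item If $Y(T)=0$, then $Y\otimes e_B\in\Nn_U$ for some $B\in U$ whose order is only divisible by primes that are finite for $U$.
\item If $Y(T)\ne0$, then $V\otimes e_G\in\langle Y,\Nn_U\rangle$ for some $G\in U$.
\end{enumerate}
\begin{proof}
Evaluating at $T$ shows that the conclusion of (1) implies $Y(T)=0$, and that the conclusion of (2) implies $Y(T)\ne0$. So it is enough to prove that one of the two conclusions holds.

Let $I$ and $I'$ be the sets of infinite and finite primes, so that $T_{I'}$ is small. Let $Y$ have level $m$ and put $B=(T_{I'})_{[m]}$. Define $j\colon\Epi_{U_I}\to\Epi_U$ by $j(A)=A\times B$. Then $j^*e_H$ is the tensor product of $\Sigma^\infty_+\Epi(B,H_{I'})$ with the restriction of $e_{H_I}$, which is representable or zero. Hence $j^*Y$ is compact. Moreover, for $G\in U$ any surjection $G\to B$ induces an equivalence
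\begin{equation}\label{eq:reduce}
Y(G_I\times B)\xrightarrow{\ \simeq\ }Y(G)
\end{equation}
by \eqref{eq:level}. If $j^*Y=0$, this shows that $Y\otimes e_B\in\Nn_U$.

Otherwise, choose $A$ and $N$ for $j^*Y$ as in Proposition~\ref{prop:top-cell}. By \eqref{eq:reduce}, the restriction of $Y$ to $(\Epi_U)_{/A\times B}$ is pulled back from the restriction of $j^*Y$ to $(\Epi_{U_I})_{/A}$, so it has the constant presheaf $N$ as a retract. Taking left Kan extensions to $\Epi_U$, we see that $N\otimes e_{A\times B}$ is a retract of $Y\otimes e_{A\times B}$ there. By (C2) and Lemma~\ref{lemma:restriction}, the conclusion of (2) holds with $G=A\times B$.
\end{proof}
\end{prop}

In particular, $\Pp(T,h)$ only depends on $h$ and on the age $U$ of $T$, and we denote it by $\Pp(U,h)$. Part (1) also shows:

\begin{cor}\label{cor:same-height}
Let $U'\subset U$ be ages such that $U'_q=U_q$ for all primes $q$ that are finite for $U$. Then $\Pp(U,h)\subset\Pp(U',h)$.\qed
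\end{cor}

\begin{thm}\label{thm:points}
The map $(U,h)\mapsto\Pp(U,h)$ is a homeomorphism from the space $\Age(\Ff)\times\{0,\dots,n\}$ to $\Spc(\Kk_n)$ with its constructible topology. Every ideal of $\Kk_n$ is an intersection of primes. We have $X\in\langle Y\rangle$ if and only if $K(h)_*\Phi^GY=0$ implies $K(h)_*\Phi^GX=0$ for all $G\in\Ff$ and $h\le n$.
\begin{proof}
Let $\Qq$ be a prime of height $h$ and age $U$, viewed as a prime of $\Kk_h$. Then $\Nn_U\subset\Qq$ by Lemma~\ref{lemma:age}, while $V\otimes e_G\notin\Qq$ for $G\in U$. So an object $Y\in\Mm_h$ lies in $\Qq$ in case (1) of Proposition~\ref{prop:dichotomy}, and it does not in case (2). Thus $\Qq=\Pp(U,h)$, and our map is bijective. The primes of height $h$ whose age contains a given group form a constructible set. The inverse map is therefore a continuous bijection from a compact space to a Hausdorff space, hence a homeomorphism.

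Next, let $\Ii\subset\Kk_n$ be an ideal, with associated localizing subcategory $\mathrm{Loc}(\Ii)$, and let $X\notin\Ii$. By (C1) the spectra $L_hV_h$ with $h\le n$ generate $L_n\Sp$. So there is an $h$ such that $X'=V\otimes X$ is not in the ideal $\Ii_h=\mathrm{Loc}(\Ii)\cap\Mm_h$. As $V\otimes\Ii\subset\Ii_h$, it suffices to find an age $U$ with $\Ii_h\subset\Pp(U,h)$ and $X'\notin\Pp(U,h)$.

By Lemma~\ref{lemma:restriction}, the assignment $U\mapsto\Nn_U$ turns intersections of chains into unions. Zorn's Lemma thus gives a minimal quotient-closed $U\subset\Ff$ with $X'\notin\Jj\coloneqq\langle\Ii_h,\Nn_U\rangle$, and clearly $U\ne\emptyset$. Let $\Ll\subset\Dd_h$ be the localizing subcategory generated by $\Jj$; this is a tensor ideal with $\Ll\cap\Mm_h=\Jj$.

For $G\in U$ let $\chi_G$ be the suspension spectrum of the image of $\Epi(-,G)\to*$. It is the realization of the \v Cech nerve, hence a colimit of positive tensor powers of $e_G$. By minimality of $U$, the object $X'$ lies in the ideal generated by $\Jj$ and by the $V\otimes e_H$ for groups $H$ surjecting onto $G$. As $\chi_G\otimes e_H\simeq e_H$ for these groups, the cofiber of $\chi_G\otimes X'\to X'$ lies in $\Ll$. For $G,H\in U$ we therefore have $\chi_G\otimes\chi_H\otimes X'\notin\Ll$, and hence
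\[
e_G\otimes e_H\otimes X'\notin\Jj.
\]
In particular $e_G\otimes e_H$ does not vanish on $U$, so $U$ is an age. It also follows that $X'$ does not satisfy the conclusion of Proposition~\ref{prop:dichotomy}(1), so $X'\notin\Pp(U,h)$. Finally, $V\otimes e_G\notin\Jj$ for all $G\in U$, so no $Y\in\Ii_h$ satisfies the conclusion of (2). Thus $\Ii_h\subset\Pp(U,h)$.

For the last claim, the condition is clearly necessary. Assume that it holds, and that $Y\in\Pp(U,h)$. By Proposition~\ref{prop:dichotomy}(1), $K(h)_*\Phi^GY$ vanishes for all sufficiently large $G\in U$. The same then holds for $X$, so $X\in\Pp(U,h)$. As $\langle Y\rangle$ is an intersection of such primes, it contains $X$.
\end{proof}
\end{thm}

\subsection{The topology}
A spectral space is determined by its constructible topology and its specialization order, so it only remains to describe the latter.

\begin{thm}\label{thm:topology}
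We have $\Pp(U,h)\subset\Pp(U',t)$ if and only if $k=h-t\ge0$ and the following hold for every prime $q$, where steps and $(-)^+$ are taken in the family $\Ff_q$.
\begin{enumerate}
\item If $q$ is finite for $U$, so that $U_q$ is the age of a finitely generated group $T_q$, then $U'_q$ is the age of a group that arises from $T_q$ in $k$ steps.
\item If $q$ is infinite for $U$, then $U'_q\subset U_q^{+k}$.
\end{enumerate}
Taking supports is a bijection from the ideals of $\Kk_n$ to those open subsets of $\Age(\Ff)\times\{0,\dots,n\}$ that contain $(U,h)$ whenever they contain such a pair $(U',t)$.
\begin{proof}
The intersection of $\Pp(U,h)$ with the subcategory $\Kk_n(\Ff_q)$ is $\Pp(U_q,h)$, which contains $\Ii(U_q,h)$. The conditions are therefore necessary by Theorem~\ref{thm:blueshift} and Proposition~\ref{prop:bound}.

Conversely, assume that they hold and let $X\in\Pp(U,h)$. As $X$ has finite level, we may assume that only finitely many primes occur in $\Ff$. Let $I$ be the set of infinite primes for $U$. For $q\notin I$, choose groups $T_q=T_{q,0},\dots,T_{q,k}$ that realize the steps in (1), and put $T_j=\prod_{q\notin I}T_{q,j}$. By passage to the colimit, it is enough to show that $X\in\Pp(T_k\times H,t)$ for every $H\in U'_I$. By (2) there is a chain $H_0\trianglelefteq\dots\trianglelefteq H_k=H$ with $H_0\in U_I$ whose quotients are cyclic $p$-groups.

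Let $\Omega=\prod_{q\in I}C_q^{\mathbb N}$. We claim that $X\in\Pp(T_j\times H_j\times\Omega,h-j)$ for $0\le j\le k$; by Corollary~\ref{cor:same-height}, the case $j=k$ gives what we need. The same corollary gives the case $j=0$.

Assume the claim for some $j<k$. Let $T'$ be the fiber product over $\Z_p$ of the chosen $1$-extensions of the groups $T_{q,j}$ and of the $1$-extension $H_{j+1}\times_{H_{j+1}/H_j}\Z_p$ of $H_j$. This is a $1$-extension of $T_j\times H_j$. The group $T'_\Ff$ has $q$-component $T_{q,j+1}$ for $q\notin I$, and it surjects onto $H_{j+1}$. For every finite quotient $\Omega'$ of $\Omega$, Corollaries~\ref{cor:same-height} and~\ref{cor:inclusion} show that
\[
X\in\Pp(T_j\times H_j\times\Omega',h-j)\subset\Pp(T'\times\Omega',h-j-1).
\]
Passing to the colimit we get $X\in\Pp(T'\times\Omega,h-j-1)$, and Corollary~\ref{cor:same-height} now yields the claim for $j+1$.

Finally, all ideals are radical by Theorem~\ref{thm:points}, so they correspond to Thomason subsets \cite[Theorem~4.10]{Balmer}. These are the specialization closed subsets that are open in the constructible topology.
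\end{proof}
\end{thm}

\begin{ex}
For $q\ne p$, a step in $\Ff_q$ replaces $T_q$ by its coinvariants for an action of $\Z_p$, and $U_q^+=U_q$. For abelian $p$-groups, a step replaces $T$ by the product of $\Z_p$ with such a group of coinvariants.

For elementary abelian $p$-groups, an age is a rank $r\in\mathbb N\cup\{\infty\}$. The coinvariants of a unipotent automorphism of $\mathbb F_p^r$ can have any dimension from $1$ to $r$ if $r\ge1$. So for finite $r$ the primes strictly containing $\Pp(r,h)$ are the
\[
\Pp(s,h-k)\qquad\text{with}\qquad1\le k\le h\quad\text{and}\quad\min(2,r+k)\le s\le r+k,
\]
while $\Pp(\infty,h)$ is contained in all primes of height at most $h$. For $n=0$ this recovers the computation for this family in \cite{BBPSW2}.
\end{ex}

\appendix
\section{Splitting off the top cell}
In this appendix we prove Proposition~\ref{prop:top-cell}, whose statement is as follows.

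\begin{prop*}
Let $U$ be a set of finite nilpotent groups that is closed under quotients, and such that $A\times C_q\in U$ whenever $A\in U$ and $q$ divides $|A|$. Let $Y\ne0$ be a compact object of $\Fun(\Epi_U^\op,\Sp_{K(h)})$. Then there are a group $A\in U$ and a compact $N\ne0$ in $\Sp_{K(h)}$ such that the constant presheaf $N$ is a retract of the restriction of $Y$ to the slice $(\Epi_U)_{/A}$.
\begin{proof}
\emph{Step 1: the top cell.} Choose a minimal finite set $\Sigma\subset U$ such that $Y$ lies in the thick subcategory generated by the $V\otimes e_H$ with $H\in\Sigma$. Let $G\in\Sigma$ have maximal order and put $\Sigma'=\Sigma\smallsetminus\{G\}$; no group in $\Sigma'$ surjects onto $G$. Consider the cofiber sequence
\[
Y'\to Y\to Y'',
\]
where $Y'$ is the left Kan extension of $Y|_{\Sigma'}$. Checking on generators shows that $Y'$ lies in the thick subcategory generated by the $V\otimes e_H$ with $H\in\Sigma'$, and that $Y''$ lies in the one generated by $V\otimes e_G$. So $Y''$ is left Kan extended from $W_G$ and $N\coloneqq Y''(G)$ is compact. By minimality of $\Sigma$ we have $N\ne0$.

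For a surjection $\gamma\colon A\to G$ let $c_\gamma\colon Y''(A)\to N$ be the projection onto the summand of \eqref{eq:induced} indexed by $\ker\gamma$. For $w\in W_G$, the groupoid $\Epi(A,w)$ is the disjoint union of the surjections with kernel $\ker\gamma$ and the remaining ones, functorially in $w$ and in $\gamma\in(\Epi_U)_{/G}$. The maps $c_\gamma$ therefore form a natural transformation from $Y''$ to the constant presheaf $N$ on this slice. Moreover, if $\alpha\colon A'\to A$ and $\gamma'\colon A'\to G$ are surjections with $\ker\alpha\not\subset\ker\gamma'$, then $c_{\gamma'}\alpha^*\simeq0$.

\emph{Step 2: a difference operator.} Let $A=G\times P\in U$, where $P$ is abelian of squarefree exponent, and let $\gamma\colon A\to G$ be the projection. Let $\Lambda$ be the set of central subgroups $D\le A$ of prime order that are not contained in $P$. Put $A'=A\times\prod_{D\in\Lambda}D$. This group lies in $U$ and is again of the above form, with projection $\gamma'\colon A'\to G$. For $S\subset\Lambda$ we have a surjective homomorphism
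\[
\alpha_S\colon A'\to A,\qquad\big(a,(z_D)_D\big)\mapsto a\prod_{D\in S}z_D.
\]
We consider the natural transformation $\theta=\sum_S(-1)^{|S|}\alpha_S^*$ from evaluation at $A$ to evaluation at $A'$.

If $D\in S$ and $1\ne z\in D$, then the element of $A'$ with $a=z^{-1}$, $z_D=z$, and all other components trivial lies in $\ker\alpha_S$ but not in $\ker\gamma'$. So $c_{\gamma'}\alpha_S^*\simeq0$ for $S\ne\emptyset$. As $\gamma'=\gamma\alpha_\emptyset$, we get
\begin{equation}\label{eq:coefficient}
c_{\gamma'}\theta\simeq c_\gamma.
\end{equation}

We claim that $\theta\colon e_H(A)\to e_H(A')$ is null for $H\in\Sigma'$. It suffices to check this on the component of a surjection $\beta\colon A\to H$. As $H$ does not surject onto $G$, the normal subgroup $\gamma(\ker\beta)$ of $G$ is non-trivial. Since $G$ is nilpotent, this subgroup contains a central element $g$ of some prime order $q$. Any lift $(g,x)\in\ker\beta$ is central in $A$, and its $q$-primary part generates a subgroup $D\in\Lambda$ with $D\subset\ker\beta$. On the component of $\beta$, the functors $\alpha_S^*$ and $\alpha_{S\cup\{D\}}^*$ are then equal for all $S\not\ni D$. So the terms of $\theta$ cancel in pairs, proving the claim.

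\emph{Step 3: conclusion.} Put $A_0=G$ and $A_{k+1}=A_k'$, with projections $\gamma_k\colon A_k\to G$. Let $\Theta(Z)$ be the colimit in $\Sp_{K(h)}$ of the spectra $Z(A_k)$ along the maps $\theta$. This is an exact functor of $Z$, and it kills $V\otimes e_H$ for $H\in\Sigma'$. Hence $\Theta(Y')=0$ and $\Theta(Y)\simeq\Theta(Y'')$.

As $N$ is compact, there are a $k$ and a map $s\colon N\to Y(A_k)$ lifting the map $\theta^k\colon N=Y''(A_0)\to Y''(A_k)$. By \eqref{eq:coefficient} we have $c_{\gamma_k}\theta^k\simeq\mathrm{id}_N$. On the slice over $A=A_k$, the map $s$ extends uniquely to a map out of the constant presheaf $N$. The composite
\[
N\xrightarrow{\ s\ }Y\longrightarrow Y''\xrightarrow{\ c\ }N
\]
of presheaves on this slice is homotopic to the identity at the terminal object, and hence it is homotopic to the identity.
\end{proof}
\end{prop*}

\begin{thebibliography}{99}
\bibitem{BDL} W. Balderrama, J. M. Davies, and S. Linskens, \emph{An algebraic model for rational ultracommutative rings}, arXiv:2605.06515.
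\bibitem{Balmer} P. Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. \textbf{588} (2005), 149--168.
\bibitem{BS} P. Balmer and B. Sanders, \emph{The spectrum of the equivariant stable homotopy category of a finite group}, Invent. Math. \textbf{208} (2017), 283--326.
\bibitem{BBPSW1} M. Barrero, T. Barthel, L. Pol, N. Strickland, and J. Williamson, \emph{Global representation theory: Homological foundations}, arXiv:2505.21449.
\bibitem{BBPSW2} M. Barrero, T. Barthel, L. Pol, N. Strickland, and J. Williamson, \emph{The spectrum of global representations for families of bounded rank and VI-modules}, arXiv:2506.21525.
\bibitem{BHNNNS} T. Barthel, M. Hausmann, N. Naumann, T. Nikolaus, J. Noel, and N. Stapleton, \emph{The Balmer spectrum of the equivariant homotopy category of a finite abelian group}, Invent. Math. \textbf{216} (2019), 215--240.
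\bibitem{BHLM} R. Burklund, M. Hausmann, I. Levy, and L. Meier, \emph{Periodicity in $G$-spectra}, arXiv:2612.04707.
\bibitem{Glasman} S. Glasman, \emph{Stratified categories, geometric fixed points and a generalized Arone--Ching theorem}, arXiv:1507.01976.
\bibitem{Hausmann} M. Hausmann, \emph{Symmetric spectra model global homotopy theory of finite groups}, Algebr. Geom. Topol. \textbf{19} (2019), 1413--1452.
\bibitem{HKR} M. J. Hopkins, N. J. Kuhn, and D. C. Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. \textbf{13} (2000), 553--594.
\bibitem{HopkinsLurie} M. J. Hopkins and J. Lurie, \emph{Ambidexterity in $K(n)$-local stable homotopy theory}, preprint, 2013.
\bibitem{HS} M. J. Hopkins and J. H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998), 1--49.
\bibitem{HoveyStrickland} M. Hovey and N. P. Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999), no.~666.
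\bibitem{KL} N. J. Kuhn and C. J. R. Lloyd, \emph{Chromatic fixed point theory and the Balmer spectrum for extraspecial $2$-groups}, Amer. J. Math. \textbf{146} (2024).
\bibitem{Lenz} T. Lenz, \emph{Global homotopy theory via spectral Mackey functors}, arXiv:2202.07272.
\bibitem{LNP} S. Linskens, D. Nardin, and L. Pol, \emph{Global homotopy theory via partially lax limits}, Geom. Topol. \textbf{29} (2025); arXiv:2206.01556.
\bibitem{Lurie} J. Lurie, \emph{Elliptic cohomology III: Tempered cohomology}, preprint, 2019.
\bibitem{Neeman} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 547--566.
\bibitem{Ravenel} D. C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies, vol.~128, Princeton University Press, 1992.
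\bibitem{Schwede} S. Schwede, \emph{Global homotopy theory}, New Mathematical Monographs, vol.~34, Cambridge University Press, 2018.
\bibitem{Stapleton} N. Stapleton, \emph{Transchromatic generalized character maps}, Algebr. Geom. Topol. \textbf{13} (2013), 171--203.
\end{thebibliography}
\end{document}
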